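\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\intr}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Asymptotically minimal cubature formulas on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every planar convex domain with a smooth positive weight is shown to admit cubature formulas of degree $n$ with positive coefficients and $n^2/6+o(n^2)$ interior nodes. This is the number predicted by counting parameters, and it is best possible for a generic weight. The formulas are assembled from periodic ones, adapted to the local frequency sets that govern the asymptotics of Christoffel function. Applications to the sphere and to isometric embeddings are included.
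\end{abstract}

\maketitle

\section{Introduction, results and remarks}

Let $D\subset\R^d$ be a convex body, let $w\in L_1(D)$ be a positive weight, and let $\P_n$ be the space of real polynomials in $d$ variables of total degree at most $n$. The corresponding Christoffel function is
\[
\lambda_n(D,w,x)=\min\Big\{\int_D p^2w:\ p\in\P_n,\ p(x)=1\Big\},
\]
and $w$ is dropped from the notation when $w\equiv1$. For $d=1$, its values at the zeros of an orthogonal polynomial are the coefficients of the Gaussian quadrature. That formula uses every available parameter: $N$ nodes and $N$ coefficients integrate a space of dimension $2N$.

In several variables, a \emph{positive cubature formula of degree $n$} is an identity
\begin{equation}\label{cub}
\int_D p\,w=\sum_{i=1}^N c_i\,p(x_i),\quad p\in\P_n,
\qquad c_i>0,\quad x_i\in\intr D.
\end{equation}
Let $N_n(D,w)$ be the least possible $N$. A node now carries $d+1$ parameters, so an analogue of the Gaussian quadrature should have about $\dim\P_n/(d+1)$ nodes. In the plane this is $n^2/6$. This count has long served as the benchmark for cubature. It appears in McLaren's work on the sphere~\cite{Mc}, and numerically computed formulas of moderate degree come close to it, see, e.g.,~\cite{XG}.

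The proved bounds are far from this prediction. In the plane, Tchakaloff's theorem~\cite{Tc} gives about $n^2/2$ nodes. Riener and Schweighofer~\cite{RS} obtained about $3n^2/8$ nodes, not necessarily lying in $D$. Products of Gaussian formulas give about $n^2/4$ nodes on the square, the triangle and the disc~\cite{St}. The classical lower bound is $\dim\P_{\lfloor n/2\rfloor}\sim n^2/8$, and M\"oller's refinement~\cite{Mo} affects only lower order terms. The order $n^2/8$ is attained for special weights, such as Chebyshev weights on the square~\cite{MP}. To our knowledge, the constant $1/4$ has not been improved for the uniform weight on any of the three classical domains.

Our approach goes through the local structure of $\P_n$ that is measured by Christoffel function. The behavior of $\lambda_n$ on convex domains was estimated in~\cite{Pr} and, for planar domains, determined up to a constant in~\cite{Pr2}. Its weak asymptotics is known from~\cite{BBW}, and the connection with sampling of band-limited functions was developed in~\cite{BO}. Recently Huang~\cite{Hu} showed that on a centrally symmetric body $\P_n$ is locally a Paley--Wiener space. He used this to study approximate discretization of the $L_2$ norm and to bound the size of exact formulas from below. In particular, he found a weight on the square that requires at least $n^2/6+o(n^2)$ nodes for even degrees $n$. We prove the matching upper bound on every planar convex body.

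We call $w$ \emph{admissible} if it is integrable on $D$, and positive and infinitely differentiable in $\intr D$. We write $|A|$ for the volume of a set $A$ and $\|f\|_A=\sup_A|f|$. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-i\xi\cdot x}dx$. Constants $c$ are positive and may change from line to line.

\begin{theorem}\label{main}
For every planar convex body $D$ and every admissible weight $w$,
\[
N_n(D,w)\le \frac{n^2}{6}+o(n^2),\qquad n\to\infty .
\]
\end{theorem}

The constant cannot be lowered on any domain.

\begin{theorem}\label{sharp}
Let $D\subset\R^d$ be a convex body. For all positive $w\in C^\infty(D)$ outside a set of first category, $N_n(D,w)\ge\dim\P_n/(d+1)$ for every $n$. Hence, if $d=2$, then $N_n(D,w)/n^2\to1/6$ for all such $w$.
\end{theorem}

Theorem~\ref{main} has two parts. The first is valid in all dimensions and reduces the problem to a periodic one. For $x\in\intr D$ let $B_x$ be the set of velocities at $x$ of ellipses inscribed in $D$, that is, the set of $v\in\R^d$ such that for some $b\in\R^d$
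\[
x+v\sin\theta+b(1-\cos\theta)\in D\quad\text{for all }\theta\in\R .
\]
This is an origin-symmetric convex body. Its polar $\Omega_x$ is the \emph{local spectrum} of $D$ at $x$.

Let $\Omega\subset\R^d$ be an origin-symmetric convex body, let $\Gamma$ be a lattice, and let $\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. Consider a $\Gamma$-periodic measure $\sigma=\sum_{y\in\Lambda}c_y\delta_y$, where $c_y>0$ and $\Lambda$ is a finite union of cosets of $\Gamma$. We call $\sigma$ a \emph{stable rule for $\Omega$} if
\begin{itemize}
\item[(i)] the Fourier coefficients of $\sigma$ at the points of $\Gamma^*\cap\Omega$ are those of Lebesgue measure;
\item[(ii)] $\|F\|_{L_2}^2\le c\sum_{y\in\Lambda}\big(|F(y)|^2+|\nabla F(y)|^2\big)$ for all $F\in L_2(\R^d)$ with $\widehat F$ supported in $\Omega$.
\end{itemize}
Let $\rho(\sigma)$ be the number of points of $\Lambda$ per unit volume, and put
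\[
\kappa(\Omega)=\inf\big\{(2\pi)^d\rho(\sigma)/|\Omega|:\ \sigma\text{ is a stable rule for }\Omega\big\}.
\]
This quantity is invariant under invertible linear maps.

\begin{theorem}\label{reduction}
For every convex body $D\subset\R^d$ and every admissible weight $w$,
\[
\limsup_{n\to\infty}\frac{N_n(D,w)}{\dim\P_n}\le\sup_{x\in\intr D}\kappa(\Omega_x).
\]
\end{theorem}

The second part solves the periodic problem in the plane.

\begin{theorem}\label{periodic}
$\kappa(\Omega)=1/3$ for every origin-symmetric planar convex body $\Omega$.
\end{theorem}

Theorem~\ref{main} is an immediate consequence of these two results.

\begin{remark}
The proof of Theorem~\ref{periodic} starts from the lattice formula of an affinely regular hexagon inscribed in $\Omega$. Lattice formulas for the hexagon itself are known, see~\cite{LSX}. What remains of $\Omega$ is three pairs of caps. These are removed by rows of nodes with much smaller coefficients, and each new node removes three dimensions. A connectedness argument selects the hexagon for which the caps run out together.
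\end{remark}

\begin{remark}
Placing double points on a line and passing to a limit is the idea of the Horace method of Alexander and Hirschowitz~\cite{AH}. That method concerns generic complex data, whereas we must represent one prescribed functional with positive coefficients. In the proof of Theorem~\ref{reduction}, gluing local lattices and controlling the remainder by a trace is similar to the construction of approximate rules in~\cite{Hu}. Exactness is then obtained by a topological argument, as it is for spherical designs in~\cite{BRV}.
\end{remark}

\begin{remark}
The proof gives no explicit bound for the term $o(n^2)$, and some of the coefficients it produces are very small. For $d\ge3$ we prove only the reduction and the inequality $\kappa\ge1/(d+1)$. Whether equality holds there remains open.
\end{remark}

\section{Tools and auxiliary results}

We use four known results. The first is Richter's form of Tchakaloff's theorem~\cite{Ri}. If a finite positive measure is concentrated on a set $Y$, and $W$ is a finite-dimensional space of integrable functions, then some positive measure with at most $\dim W$ atoms, all in $Y$, has the same integrals on $W$.

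The second is the pair of Markov and Nikol'skii inequalities on a convex body (see, e.g.,~\cite{DP}):
\begin{equation}\label{markov}
\|\nabla p\|_D\le c(D)n^2\|p\|_D,\qquad \|p\|_D\le c(D)n^d\|p\|_{L_2(D)},\qquad p\in\P_n .
\end{equation}

The third is due to Burns, Levenberg, Ma'u and R\'ev\'esz~\cite[Theorems~1.1 and~4.1]{BLMR}. The pluripotential equilibrium measure of $D$ is absolutely continuous, with the density
\begin{equation}\label{omega}
\omega(x)=d!\,(2\pi)^{-d}|\Omega_x|,\qquad \int_D\omega=1,
\end{equation}
and $\omega$ is continuous in $\intr D$.

The fourth is the theorem of Berman, Boucksom and Witt Nystr\"om~\cite[Theorem~B]{BBW}, which applies to Lebesgue measure on $D$ by~\eqref{markov}:
\begin{equation}\label{bbw}
\frac{dx}{\lambda_n(D,x)\dim\P_n}\to\omega(x)\,dx\quad\text{weakly on }D.
\end{equation}

The next lemma says that near $x_0$ a polynomial of degree $n$ has essentially no frequencies outside $n\Omega_{x_0}$.

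\begin{lemma}\label{band}
Let $x_0\in\intr D$ and $\eps>0$. There are a ball $U$ centered at $x_0$ and a compact set $D'\subset\intr D$ such that for every $\chi\in C_0^\infty(U)$ and every $m$
\[
|\widehat{\chi p}(\xi)|\le c\,|\xi|^{-m}\|p\|_{D'},\qquad p\in\P_n,\quad \xi\notin(1+\eps)n\,\Omega_{x_0},
\]
with $c$ independent of $n$, $p$ and $\xi$.
\end{lemma}

\begin{proof}
Put $t=(1+\eps)^{-1/2}$, and let $D'\subset\intr D$ be a compact neighborhood of $x_0+t(D-x_0)$. For each $v\in tB_{x_0}$ there is $b$, $|b|\le\operatorname{diam}D$, such that the ellipse $y+v\sin\theta+b(1-\cos\theta)$ lies in $D'$ for all $y$ in a fixed neighborhood of $x_0$. On this ellipse $p$ is a trigonometric polynomial of degree at most $n$, so at complex $\theta$ it is bounded by $e^{n|\operatorname{Im}\theta|}\|p\|_{D'}$. Taking $\sin\theta=-is$, we find $U$ and $s_0>0$ such that
\[
|p(x-isv)|\le e^{ns}\|p\|_{D'},\qquad x\in U,\quad 0\le s\le s_0,\quad v\in tB_{x_0}.
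\]
Choose $v\in tB_{x_0}$ maximizing $\xi\cdot v$. Then $n<t\,\xi\cdot v$, so $\xi\cdot v-n\ge c|\xi|$. With $F(z)=p(z)e^{-i\xi\cdot z}$, set
\[
I(s)=\int\sum_{k=0}^m\frac{(-is)^k}{k!}\,\partial_v^k\chi(x)\,F(x-isv)\,dx .
\]
Integration by parts gives $I'(s)=i\frac{(-is)^m}{m!}\int\partial_v^{m+1}\chi(x)F(x-isv)\,dx$. We have $|F(x-isv)|\le e^{-cs|\xi|}\|p\|_{D'}$ on $U$, and the lemma follows from $\widehat{\chi p}(\xi)=I(s_0)-\int_0^{s_0}I'$.
\end{proof}

Now let $W$ be a finite-dimensional space of real trigonometric polynomials on the torus $\R^2/2\pi\Z^2$. A function \emph{vanishes doubly} at a point if its value and gradient are zero there. A \emph{relation} on $W$ is a finitely supported positive measure that annihilates $W$. It is \emph{nondegenerate} if no nonzero $f\in W$ vanishes doubly at all of its atoms. Let $\nu(W)$ be the least number of atoms of a nondegenerate relation, with $\nu(\{0\})=0$.

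\begin{lemma}\label{nu}
\begin{itemize}
\item[(a)] If $W'\subset W$, then $\nu(W')\le\nu(W)$.
\item[(b)] If $W_k\to W$ in the Grassmannian of a finite-dimensional space, then $\nu(W_k)\le\nu(W)$ for large $k$.
\item[(c)] If $\sigma$ is a relation on $W$ with $N$ atoms, and $W'\subset W$ is the subspace of functions vanishing doubly at these atoms, then $\nu(W)\le N+\nu(W')$.
\item[(d)] If all functions in $W$ have mean zero, then $\nu(W)\le2\dim W$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear. Vary the atoms and masses of a relation and regard the result as an element of $W^*$. The range of the derivative of this map is the annihilator of the functions that vanish doubly at the atoms. For a nondegenerate relation the map is therefore a submersion. Part (b) follows from the implicit function theorem, since nondegeneracy is an open condition.

For (c), take a nondegenerate relation $\sigma'$ on $W'$ with $\nu(W')$ atoms. Vary $\sigma$ and $\sigma'$ in smooth families $\sigma(u)$ and $\sigma'(u')$, with $\sigma(0)=\sigma$ and $\sigma'(0)=\sigma'$. Restrict the parameters so that the derivative $L$ of $\sigma(u)\in W^*$ at $0$ is an isomorphism onto the annihilator of $W'$, and the derivative of $\sigma'(u')|_{W'}$ at $0$ is an isomorphism onto $(W')^*$. The map
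\[
(\eta,u,u')\mapsto\eta^{-1}\sigma(\eta u)+\sigma'(u')\in W^*
\]
extends smoothly to $\eta=0$, where it equals $Lu+\sigma'(u')$. As $\sigma'$ annihilates $W'$, the map vanishes at some point $(0,u_0,0)$, and its derivative in $(u,u')$ is invertible there. Hence for small $\eta>0$ there is a relation $\sigma(\eta u)+\eta\sigma'(u')$ on $W$, with atoms arbitrarily close to those of $\sigma+\sigma'$. No nonzero $f\in W$ vanishes doubly at the latter atoms, so this relation is nondegenerate.

For (d), choose $g=\dim W$ points $y_i$ at which no nonzero $f\in W$ vanishes simultaneously. Choose $k\in W$ with $\int kf=\sum f(y_i)$ for $f\in W$. For small $\eta>0$ the measure $(1-\eta k)dx$ is positive. Replace it on $W$ by a measure with at most $g$ atoms, and add $\eta\sum\delta_{y_i}$.
\end{proof}

We finish with some plane geometry. Put $a_1=(1,0)$, $a_2=(0,1)$, $a_3=(-1,-1)$. Whenever the indices $i,j,k$ of these vectors appear together, $\{i,j,k\}=\{1,2,3\}$. For an origin-symmetric compact convex set $K$ and a vector $e$, define the erosion and the width
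\[
K\ominus e=\{\xi:\xi\pm e/2\in K\},\qquad \ell_e(K)=2\max_{\xi\in K}\det(e,\xi),
\]
with $\ell_e(\emptyset)=0$. Erosions commute, and $\ell_e(K)$ is a seminorm in $e$. Moreover,
\begin{equation}\label{erosion}
\ell_e(K\ominus a)\le\big(\ell_e(K)-|\det(e,a)|\big)_+,\qquad
|K|-|K\ominus te|\ge t\,\ell_e(K\ominus te)
\end{equation}
for $t\ge0$. The second inequality holds because every line parallel to $e$ that meets $K\ominus te$ loses a segment of length $t|e|$.

\begin{lemma}\label{hexagon}
Let $\Omega$ be an origin-symmetric strictly convex body with $a_1,a_2,a_3\in\partial\Omega$, and let $L_i=\Omega\ominus a_j\ominus a_k$.
\begin{itemize}
\item[(a)] $\Z^2\cap\intr\Omega=\{0\}$, and every set $(\xi+\Z^2)\cap\intr\Omega$ is contained in a set of the form $\{\xi_0+(\pm a_j\pm a_k)/2\}$.
\item[(b)] $|\Omega|=3+|L_1|+|L_2|+|L_3|$.
\item[(c)] Let $0<\beta<1$, and let $K_i\subset\beta L_i$ be origin-symmetric compact convex sets, at least two of which have positive area. Then there are $i$ and $e\in\R^2$ with
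\[
0<\ell_e(K_i)\le\ell_e(K_j)+\ell_e(K_k)<|\det(e,a_i)|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The lines through integer points parallel to the $a_i$ cut the plane into triangles. Six of them form the hexagon with vertices $\pm a_i$. Adding the six triangles attached to its sides gives a star. The star contains $\Omega$, since otherwise a vertex of the hexagon would be interior to $\Omega$. This proves the first claim in (a).

Let $\xi$ be interior to a triangle $\Delta$, and let $g\in\Z^2$. The point $\xi-g$ is in the star only if $g$ is a vertex of $\Delta$ or the far vertex of an adjacent triangle. The three vertices of $\Delta$ give points of $\intr\Omega$. Two far vertices differ by $\pm2a_i$, so at most one of them gives a point of $\intr\Omega$. This proves (a) for such $\xi$, and a small shift gives (a) for all $\xi$. It also shows that almost every coset of $\Z^2$ has three or four points in $\Omega$. The cosets with four points correspond bijectively, through $\xi_0$, to the points of the three sets $L_i$, up to null sets. This gives (b).

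For (c), we may assume that $K_1$ and $K_2$ have positive area and that $\ell_{a_3}(K_1)\le\ell_{a_3}(K_2)$. Write $p(e)=\ell_e(K_1)$ and $r(e)=\ell_e(K_2)+\ell_e(K_3)$. Choose $e_0=\pm a_3$ with $\det(e_0,a_1)=1$. The chords of $\Omega$ parallel to $a_3$ of length at least $|a_3|$ lie between the two sides of the hexagon parallel to $a_3$. Hence $\ell_{e_0}(\Omega\ominus a_3)\le2$. By~\eqref{erosion} we get $p(e_0)\le\beta$, and $p(e_0)\le r(e_0)$ by assumption.

Next choose $e_1$ parallel to a supporting line of $\Omega$ at $a_1$, with $\det(e_1,a_1)=1$. Then $\ell_{e_1}(\Omega)=2$. The numbers $\det(e_1,a_2)$ and $\det(e_1,a_3)$ lie in $[-1,1]$ and sum to $-1$, so their absolute values sum to $1$. By~\eqref{erosion}, $p(e_1)\le\beta$ and $r(e_1)\le\beta$.

On the segment $[e_0,e_1]$ we thus have $\det(e,a_1)=1$ and $0<p(e)\le\beta$. If $r(e_0)\le\beta$, take $e=e_0$. Otherwise take a point of the segment at which $r(e)=\beta$.
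\end{proof}

\section{Applications and examples}

Theorem~\ref{main} covers the square, the triangle and the disc, with the uniform weight and with all the classical Jacobi-type weights. In each case it replaces the $n^2/4$ nodes of the product formulas by $n^2/6+o(n^2)$.

Products of two elements of $\P_n$ span $\P_{2n}$. So exact discretization of the $L_2$ norm on $\P_n$ is the same as cubature of degree $2n$, and we obtain the following.

\begin{corollary}
Let $D$ be a planar convex body and $w$ an admissible weight. There are $N\le(\frac43+o(1))\dim\P_n$ points $x_i\in\intr D$ and numbers $c_i>0$ such that
\[
\int_Dp^2w=\sum_{i=1}^Nc_i\,p(x_i)^2,\qquad p\in\P_n .
\]
For a generic positive $w\in C^\infty(D)$ the factor $4/3$ is optimal.
\end{corollary}

In particular, the lower bound $4/3$ for the weight on the square found in~\cite{Hu} is attained.

On the sphere $S^2$, polynomials of degree at most $n$ form a space of dimension $(n+1)^2$. The count in~\cite{Mc} suggests $(n+1)^2/3$ nodes, while the product formula has about $n^2/2$.

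\begin{corollary}\label{sphere}
The surface measure on $S^2$ has centrally symmetric positive cubature formulas of degree $n$ with at most $n^2/3+o(n^2)$ nodes.
\end{corollary}

\begin{proof}
The map $x\mapsto(x_1^2,x_2^2)$ carries the surface measure to a multiple of the admissible weight $(y_1y_2(1-y_1-y_2))^{-1/2}$ on a triangle. Take a formula of degree $\lfloor n/2\rfloor$ for this weight with at most $n^2/24+o(n^2)$ nodes. Divide each coefficient equally among the eight preimages of its node. Monomials of degree at most $n$ whose exponents are all even are integrated exactly by construction. For all other monomials both sides are zero.
\end{proof}

\begin{corollary}
The form $(x_1^2+x_2^2+x_3^2)^k$ is a sum of $N\le\frac23k^2+o(k^2)$ powers $(u_i\cdot x)^{2k}$ with $u_i\in\R^3$. Equivalently, $\ell_2^3$ embeds isometrically into $\ell_{2k}^N$.
\end{corollary}

\begin{proof}
The integral of $u\mapsto(u\cdot x)^{2k}$ over $S^2$ is a positive multiple of $|x|^{2k}$. Apply Corollary~\ref{sphere} with $n=2k$ and merge antipodal nodes.
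\end{proof}

This correspondence between cubature and embeddings is classical, see~\cite{Re,LV}. The product formula gives $N\sim k^2$.

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Let $\kappa=\sup_x\kappa(\Omega_x)$ and $d\mu=w\,dx$. We may assume that $\kappa<\infty$. Fix a small $\eps>0$. By Vitali's theorem there are finitely many disjoint closed balls $U_j\subset\intr D$, with centers $x_j$, such that:
\begin{itemize}
\item Lemma~\ref{band} applies in $U_j$ with $x_0=x_j$;
\item $\omega(x_j)\le(1+\eps)\omega$ on $U_j$;
\item $\int_{\bigcup U_j}\omega>1-\eps$.
\end{itemize}
Fix a convex body $D'\subset\intr D$ whose interior contains these balls and the compact sets from Lemma~\ref{band}. Choose stable rules $\sigma_j=\sum_{y\in\Lambda_j}c_y\delta_y$ for $(1+\eps)\Omega_{x_j}$ with
\[
\rho(\sigma_j)\le(\kappa+\eps)(1+\eps)^d\,\omega(x_j)/d!.
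\]
Choose $\chi_j\in C_0^\infty(U_j)$ with $0\le\chi_j\le1$, each equal to $1$ on a slightly smaller ball. Put $\chi=\sum\chi_j$ and $Y=\{\chi<1\}$. We can arrange that there is a smooth function $\psi$, $0\le\psi\le1$, which vanishes on $Y$ and equals $1$ on $D\setminus Y'$, where $Y'\subset D$ is closed and $\int_{Y'}\omega<2\eps$.

From now on $n$ is large. The letter $C$ denotes exponents depending only on $d$, and $\eps_n$ denotes quantities that are $O(n^{-m})$ for every $m$.

\emph{Step 1: an approximate formula.} Let $\tau$ have an atom of mass $n^{-d}c_y\chi_j(z)w(z)$ at each point $z=y/n$, $y\in\Lambda_j$. By~\eqref{omega}, the number of atoms of positive mass is at most
\begin{equation}\label{count}
\big((\kappa+\eps)(1+\eps)^{d+1}+o(1)\big)\dim\P_n .
\end{equation}
Poisson summation, property (i), and Lemma~\ref{band} applied to $\chi_jw$ give
\begin{equation}\label{approx}
\Big|\int p\,d\tau-\int\chi p\,d\mu\Big|\le\eps_n\|p\|_{D'},\qquad p\in\P_n .
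\end{equation}
Let $Z$ be the set of atoms at which $\chi=1$, and define
\[
S(p,f)=\sum_{z\in Z}\big(p(z)f(z)+\nabla p(z)\cdot\nabla f(z)\big),\qquad |p|_S=S(p,p)^{1/2}.
\]

\emph{Step 2: a large subspace controlled by $Z$.} We claim that there is a subspace $G\subset\P_n$ of codimension $g\le5\eps\dim\P_n$ such that
\begin{equation}\label{G}
\|p\|_{Y\cap D}+\|\nabla p\|_{Y\cap D}\le\eps_n\|p\|_D,\qquad \|p\|_D\le n^C|p|_S,\qquad p\in G.
\end{equation}
Let $n'=n-\lfloor\sqrt n\rfloor$. Relative to the $L_2(D)$ norm, the quadratic form $\int_{Y'}f^2$ on $\P_{n'}$ has trace $\int_{Y'}\lambda_{n'}(D,x)^{-1}dx$. By~\eqref{bbw} this trace is at most $2\eps\dim\P_{n'}$. So $\int_{Y'}f^2\le\frac12\int_Df^2$ on a subspace $G'\subset\P_{n'}$ of codimension at most $4\eps\dim\P_{n'}$. By Jackson's theorem there is a polynomial $q$ of degree at most $\sqrt n$ with $\|q-\psi\|_{C^1(D)}\le\eps_n$. Put $G=qG'$. For $f\in G'$ we have $\|qf\|_{L_2(D)}\ge\frac12\|f\|_{L_2(D)}$. Together with~\eqref{markov}, this gives the first inequality in~\eqref{G}.

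For $p\in G$, write $\chi_jp=F_1+F_2$, where $\widehat F_1$ is the restriction of $\widehat{\chi_jp}$ to $(1+\eps)n\Omega_{x_j}$. By Lemma~\ref{band}, each fixed Sobolev norm of $F_2$ is at most $\eps_n\|p\|_D$. A unit cube contains $O(n^d)$ points of $\Lambda_j/n$, so the Sobolev embedding gives
\[
\sum_{z\in\Lambda_j/n}\big(|F_2(z)|^2+|\nabla F_2(z)|^2\big)\le\eps_n\|p\|_D^2 .
\]
Apply (ii) to $F_1(\cdot/n)$, and use the first inequality in~\eqref{G} at the points outside $Z$. This gives $\|\chi p\|_{L_2}\le c|p|_S+\eps_n\|p\|_D$. Also $\|(1-\chi)p\|_{L_2(D)}\le\eps_n\|p\|_D$. The second inequality in~\eqref{G} now follows from~\eqref{markov}.

\emph{Step 3: the complementary subspace.} Let
\[
W=\{f\in\P_n:S(f,p)=0\text{ for all }p\in G\}.
\]
Since $S$ is positive definite on $G$, we have $\P_n=G\oplus W$ and $\dim W=g$. Choose points $y_1,\dots,y_g\in D'$ maximizing the absolute value of the interpolation determinant of $W$. The dual basis $f_i\in W$, defined by $f_i(y_l)=\delta_{il}$, satisfies $\|f_i\|_{D'}\le1$.

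By~\eqref{markov} for $D'$, the functional $\sum\delta_{y_i}$ is represented on $\P_n$ by a density $k$ on $D'$ with $|k|\le n^C$. Let $\eta=n^{-B}$, where $B$ will be chosen large in terms of $d$. As $w$ is bounded below on $D'$, for a suitable $\eta'=n^{-C}\eta$ both measures
\[
\mu_1=\eta\mu-\eta'k\,dx|_{D'},\qquad \mu_2=(1-\eta)(1-\chi)\mu
\]
are positive. On $\P_n$ we have
\[
\mu=(1-\eta)\chi\mu+\mu_1+\mu_2+\eta'\sum\delta_{y_i},
\]
and the mass of $\mu_1$ is at most $\eta\mu(D)$. By Richter's theorem there are positive measures $\tau_1$ on $\intr D$ and $\tau_2$ on $Y\cap\intr D$, each with at most $g+1$ atoms, that agree with $\mu_1$ and $\mu_2$ on $W$ and on constants. Put
\[
\tau_0=(1-\eta)\tau+\tau_1+\tau_2+\eta'\sum\delta_{y_i},\qquad \mathcal E(f)=\int f\,d(\tau_0-\mu).
\]
By~\eqref{approx} and~\eqref{G},
\begin{equation}\label{errors}
|\mathcal E(f_i)|\le\eps_n,\qquad |\mathcal E(p)|\le n^C\eta\,|p|_S\quad\text{for }p\in G.
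\end{equation}

\emph{Step 4: the exact formula.} For $z\in Z$, let $m_z\ge cn^{-d}$ be the mass of $(1-\eta)\tau$ at $z$. Consider $h\in G$ and $b\in\R^g$ with
\begin{equation}\label{set}
|h|_S\le\eta^{2/3},\qquad \max_i|b_i|\le\eta'/2 .
\end{equation}
Modify $\tau_0$ by replacing each $m_z\delta_z$ with $(m_z+h(z))\delta_{z+\nabla h(z)/m_z}$, and by adding $\sum b_i\delta_{y_i}$. For large $B$ the masses stay positive and the moved atoms stay in $D'$. By Taylor's formula and~\eqref{markov}, the error of the modified measure on $f\in\P_n$ is
\[
\mathcal E(f)+S(h,f)+\sum b_if(y_i)+\mathcal R(h,f),\qquad |\mathcal R(h,f)|\le n^C|h|_S^2\|f\|_{D'} .
\]
Define $\tilde h\in G$ and $\tilde b\in\R^g$ by
\begin{align*}
S(\tilde h,p)&=-\mathcal E(p)-\sum b_ip(y_i)-\mathcal R(h,p),\qquad p\in G,\\
\tilde b_i&=-\mathcal E(f_i)-\mathcal R(h,f_i).
\end{align*}
By~\eqref{G} and~\eqref{errors}, $|\tilde h|_S\le n^C(\eta+\eta^{4/3})$ and $|\tilde b_i|\le\eps_n+n^C\eta^{4/3}$. So for large $B$ the continuous map $(h,b)\mapsto(\tilde h,\tilde b)$ sends the convex compact set~\eqref{set} into itself. At a fixed point the error vanishes on $G$. It also vanishes on $W$, because $S(h,f_i)=0$.

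We have obtained a formula~\eqref{cub} whose number of nodes exceeds~\eqref{count} by at most $3g+2$. Letting $\eps\to0$ completes the proof.
\end{proof}

We turn to Theorem~\ref{periodic}. For an origin-symmetric set $K$, let $V(K)$ be the space of real trigonometric polynomials with frequencies in $K\cap\Z^2$. For a space $W$, let $W^\circ$ be its subspace of functions with mean zero. Let $M$ be an even positive integer, and put
\[
s_i(x)=\sin(Ma_i\cdot x/2),\qquad i=1,2,3 .
\]
A \emph{multiplier} is a finite, possibly empty, product of functions $1-\cos(e\cdot x-\lambda)$, with $e\in\Z^2$ primitive and $\lambda/\pi$ irrational. A multiplier is nonnegative and does not vanish identically on any line $a_i\cdot x\in2\pi\Z/M$.

Let $K=(K_1,K_2,K_3)$ be a triple of origin-symmetric compact convex sets, possibly empty, and let $H=(H_1,H_2,H_3)$ be a triple of multipliers. Define $W_M(K,H)$ as the space of functions
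\begin{equation}\label{form}
f=s_2s_3H_1g_1+s_3s_1H_2g_2+s_1s_2H_3g_3,\qquad g_i\in V(MK_i),
\end{equation}
and put
\[
\Phi(K)=\limsup_{M\to\infty}M^{-2}\sup_H\nu\big(W_M(K,H)^\circ\big).
\]
By Lemma~\ref{nu}(d),
\begin{equation}\label{crude}
\Phi(K)\le2(|K_1|+|K_2|+|K_3|).
\end{equation}
The next lemma is the main step. It holds for any permutation of the indices.

\begin{lemma}\label{move}
Let $e\in\Z^2$ be primitive and let $t>0$. Suppose that
\[
0<p\le q<|\det(e,a_1)|,\qquad \ell_e(K_1)\le p,\qquad \ell_e(K_2)+\ell_e(K_3)\le q .
\]
Then $\Phi(K)\le pqt+\Phi(K')$, where
\[
K'=(K_1\ominus2qte,\ K_2\ominus pte,\ K_3\ominus pte).
\]
\end{lemma}

\begin{proof}
We use the following property of trigonometric polynomials. For points $u_1<\dots<u_{2k}<u_1+2\pi$, the positive numbers $c_j=\prod_{l\ne j}|\sin\frac{u_j-u_l}2|^{-1}$ satisfy
\begin{equation}\label{alt}
\sum_j(-1)^jc_jT(u_j)=0\qquad\text{whenever }\deg T\le k-1 .
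\end{equation}

For large $M$, choose even integers $P$, $Q$, $m$ and an integer $R$ that differ by $O(1)$ from $Mp$, $Mq$, $Mpt$ and $Mqt$, respectively, and satisfy
\begin{gather*}
Mp+2\le P\le Q,\qquad Mq+2\le Q\le M|\det(e,a_1)|,\\
m\ge Mpt,\qquad R\ge Mqt,\qquad RP\ge mQ .
\end{gather*}

\emph{The nodes.} A \emph{row} is a circle $\{e\cdot x=\lambda\}$ on the torus, parametrized with period $2\pi$. On a row, a function from $V(MK_i)$ is a trigonometric polynomial of degree at most $M\ell_e(K_i)/2$. Define points $x_j(\lambda)$ by
\[
a_1\cdot x_j(\lambda)=2\pi j/M,\qquad e\cdot x_j(\lambda)=\lambda,\qquad 0\le j<Q .
\]
For fixed $\lambda$, these are distinct consecutive zeros of $s_1$ on the row. For fixed $j$, the point $x_j(\lambda)$ moves along a line with velocity $v$, where $a_1\cdot v=0$ and $e\cdot v=1$. On that line $s_1=0$ and $s_3=-(-1)^js_2$. So a function~\eqref{form} satisfies there
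\begin{equation}\label{online}
f=-(-1)^js_2^2H_1g_1 .
\end{equation}
Fix $\lambda$, with $\lambda/\pi$ irrational, such that $s_2H_1H_2H_3\ne0$ at all the points $x_j(\lambda)$.

Let $\delta>0$ be small. On the row $\lambda+r\delta$, $0\le r<R$, take the $P$ points $x_j(\lambda+r\delta)$ with
\[
j\equiv rP,\ rP+1,\ \dots,\ rP+P-1\pmod Q .
\]
Since $P$ and $Q$ are even, the parities of these indices alternate around the row. By~\eqref{alt} and~\eqref{online}, the chosen points of each row carry positive masses that annihilate $W_M(K,H)$. Summing over the rows, we get a relation with $RP$ atoms. Each index $j$ occurs in at least $m$ rows.

\emph{Double vanishing.} Suppose that a function~\eqref{form} vanishes doubly at these atoms. By~\eqref{online}, $g_1$ and $\partial_vg_1$ vanish at $P$ points of each row. They have degree at most $P/2-1$ there, so $g_1$ vanishes doubly on all $R$ rows. At an atom we therefore have $\nabla f=(s_3H_2g_2+s_2H_3g_3)\nabla s_1$. Since $\nabla s_1\ne0$, it follows that
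\begin{equation}\label{third}
H_3g_3=(-1)^jH_2g_2\qquad\text{at every atom with index }j.
\end{equation}

\emph{The limit.} Let $W_\delta\subset W_M(K,H)^\circ$ be the subspace of functions vanishing doubly at the atoms. Along a sequence $\delta\to0$, the spaces $W_\delta$ converge to a space $W_0$. Let $f\in W_0$ be the limit of $f_\delta\in W_\delta$. Choose the triples $(g_i)$ in~\eqref{form} by a fixed linear right inverse, so that they converge as well.

In the limit, $g_1$ vanishes to order $2R$ on the row $\lambda$. By~\eqref{third}, for every $j$ the function $H_3g_3-(-1)^jH_2g_2$ vanishes to order $m$ at $x_j(\lambda)$ in the direction $v$.

We claim that $g_2$ and $g_3$ vanish to order $m$ on the row $\lambda$. Suppose that they vanish to order $l<m$, and let $G_2$, $G_3$ be the restrictions of $\partial_v^lg_2$, $\partial_v^lg_3$ to the row. Then $H_3G_3=(-1)^jH_2G_2$ at $x_j(\lambda)$, and $H_2,H_3>0$ there. Hence $(-1)^jG_2G_3\ge0$ at all $Q$ points. As $\deg(G_2G_3)\le Q/2-1$, formula~\eqref{alt} shows that $G_2G_3=0$ at these points. Then both $G_2$ and $G_3$ vanish at them. Each has degree at most $Q/2-1$, so $G_2=G_3=0$. The claim follows by induction.

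Thus, with $h=1-\cos(e\cdot x-\lambda)$, the function $g_1$ is divisible by $h^R$, and $g_2$, $g_3$ are divisible by $h^{m/2}$. Newton polygons add under multiplication, so the quotients belong to $V(MK_i')$. Therefore $W_0\subset W_M(K',H')^\circ$, where $H'=(h^RH_1,h^{m/2}H_2,h^{m/2}H_3)$. For small $\delta$ in our sequence, parts (c), (b) and (a) of Lemma~\ref{nu} give
\[
\nu\big(W_M(K,H)^\circ\big)\le RP+\nu(W_\delta)\le RP+\nu\big(W_M(K',H')^\circ\big).
\]
Since $RP=M^2pqt+O(M)$ independently of $H$, the lemma follows.
\end{proof}

Suppose that $p=\ell_e(K_1)$ and $q=\ell_e(K_2)+\ell_e(K_3)$. To first order in $t$, the passage from $K$ to $K'$ removes the area $3pqt$, which is three times its cost. We now arrange that nearly all the area is removed in this way.

\begin{proof}[Proof of the upper bound in Theorem~\ref{periodic}]
A stable rule for a body is also stable for any smaller body. Approximating from outside, we may assume that $\Omega$ is strictly convex. Fix $\eps\in(0,1)$ and $\beta\in(0,1)$.

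\emph{Step 1: a family of hexagons.} For each $b_1\in\partial\Omega$ there is a unique $b_2\in\partial\Omega$ with $\det(b_1,b_2)>0$ and $b_3=-b_1-b_2\in\partial\Omega$, and $b_2$ depends continuously on $b_1$. Move $b_1$ along the boundary to the initial position of $b_2$, with a parameter $\varphi\in[0,1]$. The triple $(b_1,b_2,b_3)$ then becomes $(b_2,b_3,b_1)$.

Let $\Omega^\varphi$ be the image of $\Omega$ under the linear map taking the current $b_i$ to $a_i$. Let $L_i^\varphi$ be the corresponding sets from Lemma~\ref{hexagon}. If $\varrho$ is the unimodular map with $\varrho a_i=a_{i+1}$ (indices modulo $3$), then
\begin{equation}\label{cyclic}
\varrho L_i^1=L_{i+1}^0 .
\end{equation}

\emph{Step 2: an erosion procedure.} For a triple $K$, an index $i$ and a primitive vector $e$, put
\begin{gather*}
p=\ell_e(K_i),\qquad r=\ell_e(K_j)+\ell_e(K_k),\qquad q=\max\{p,r\},\\
\theta_{i,e}(K)=\big(\min\{1,\ p,\ (1+\eps)r-p,\ |\det(e,a_i)|-q\}\big)_+ .
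\end{gather*}
Consider all pairs $(\varphi,K)$ such that $K_i\subset\beta L_i^\varphi$ and at least two of the $K_i$ have area at least $\eps$. Here we identify the empty set with $\{0\}$, so that these pairs form a compact set. By Lemma~\ref{hexagon}(c) and the density of rational directions, at each pair some $\theta_{i,e}$ is positive. Hence there are a finite $\varrho$-invariant set $E$ of primitive vectors and a number $c_0>0$ such that
\begin{equation}\label{progress}
\gamma(K):=\sum_{i=1}^3\sum_{e\in E}pq\,\theta_{i,e}(K)\ge c_0
\end{equation}
for all these pairs.

Let $\delta>0$, and start from $K^{(0)}=(\beta L_1^\varphi,\beta L_2^\varphi,\beta L_3^\varphi)$. To pass from $K^{(n)}$ to $K^{(n+1)}$, perform the erosions of Lemma~\ref{move} for all $i$ and all $e\in E$ with $\theta_{i,e}>0$. Take $t=\delta\theta_{i,e}$, and compute all of $p$, $q$, $\theta_{i,e}$ at $K^{(n)}$. The order of the erosions does not matter, and the hypotheses of the lemma persist because the sets only shrink. Thus
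\begin{equation}\label{cost}
\Phi(K^{(n)})\le\delta\gamma(K^{(n)})+\Phi(K^{(n+1)}).
\end{equation}

Let $A_n=\sum_i|K_i^{(n)}|$, and let $p'$, $r'$ be the values of $p$, $r$ at $K^{(n+1)}$. By~\eqref{erosion},
\[
A_n-A_{n+1}\ge\delta\sum_{i,e}\theta_{i,e}\,(2qp'+pr').
\]
If $\theta_{i,e}>0$, then $q\le(1+\eps)r$, and so $2qp+pr\ge3pq/(1+\eps)$. The nonnegative differences $p-p'$ and $r-r'$ telescope in $n$. Therefore
\begin{equation}\label{total}
\sum_{n\ge0}\delta\gamma(K^{(n)})\le\frac{1+\eps}{3}\,(A_0+c_1\delta),
\end{equation}
with $c_1$ independent of $\delta$ and $\varphi$. Fix $\delta$ so that $c_1\delta\le\eps$. By~\eqref{progress} and~\eqref{total}, there is $n_0$, independent of $\varphi$, such that at most one of the sets $K_i^{(n_0)}$ has area at least $\eps$.

\emph{Step 3: the choice of the hexagon.} Each $K_i^{(n)}$ has the form $\{\xi:\xi+X\subset\beta\Omega^\varphi\}$, with $X$ a finite symmetric set. If $X\subset\intr\beta\Omega^\varphi$, this is a convex body depending continuously on $X$ and $\varphi$. Otherwise it is contained in $\{0\}$, by strict convexity. It is upper semicontinuous in either case, so its widths and area are continuous functions of $X$ and $\varphi$. By induction on $n$, the areas $\alpha_i(\varphi)=|K_i^{(n_0)}|$ are continuous in $\varphi$.

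The procedure commutes with $\varrho$ and the cyclic shift of indices. So~\eqref{cyclic} gives $\alpha_i(1)=\alpha_{i+1}(0)$. The three closed sets $\{\varphi:\alpha_i(\varphi)\ge\eps\}$ are disjoint. If they covered $[0,1]$, one of them would be all of $[0,1]$. Then both $\alpha_i(0)$ and $\alpha_{i+1}(0)$ would be at least $\eps$, which is impossible. Hence there is $\varphi$ for which all three areas are less than $\eps$.

Fix this $\varphi$, and write $\Omega$ for $\Omega^\varphi$, which does not change $\kappa$. By~\eqref{crude}, \eqref{cost}, \eqref{total} and Lemma~\ref{hexagon}(b),
\begin{equation}\label{Phi}
1+\Phi(K^{(0)})\le\frac{1+\eps}{3}|\Omega|+7\eps .
\end{equation}

\emph{Step 4: the lattice.} By Lemma~\ref{hexagon}(a), equal masses at the $M^2$ points of $(2\pi/M)\Z^2$ form a relation on $V(M\beta\Omega)^\circ$. A function in this space vanishes doubly at these points exactly when its Fourier coefficients $\hat f(\xi)$ satisfy
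\[
\sum\hat f(\xi)=0,\qquad \sum\xi\hat f(\xi)=0
\]
in every residue class modulo $M\Z^2$. By Lemma~\ref{hexagon}(a), the frequencies in one class are among the four vertices $\xi_0+M(\pm a_j\pm a_k)/2$ of a parallelogram. Any three of these are affinely independent. So a class contributes only if all four vertices lie in $M\beta\Omega$. In that case $\xi_0\in M\beta L_i^\varphi\cap\Z^2$, and the contribution is a multiple of $e^{i\xi_0\cdot x}s_js_k$. Taking real parts, we see that $f\in W_M(K^{(0)},(1,1,1))^\circ$. By Lemma~\ref{nu} and~\eqref{Phi}, for large even $M$
\[
N:=\nu\big(V(M\beta\Omega)^\circ\big)\le M^2\Big(\frac{1+\eps}3|\Omega|+8\eps\Big).
\]

Normalize a nondegenerate relation with $N$ atoms to have total mass $(2\pi)^2$. It then integrates $V(M\beta\Omega)$ exactly. A function in this space that vanishes doubly at the atoms has mean zero, and is therefore zero.

\emph{Step 5: the stable rule.} Extend this measure periodically, dilate it by $M$, and multiply the masses by $M^2$. We get a measure $\sigma$ on a set $\Lambda$, periodic under $\Gamma=2\pi M\Z^2$, which satisfies (i) for $\beta\Omega$. Let $\widehat F$ be supported in $\beta^2\Omega$, and put
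\[
T_k(y)=\sum_{g\in\Gamma^*}\widehat F(k+g)e^{ig\cdot y},\qquad k\in[0,1/M)^2 .
\]
For large $M$, the frequencies of $T_k$ lie in $\beta\Omega$. By Parseval's identity,
\[
\sum_{\Lambda}\big(|F|^2+|\nabla F|^2\big)=c\int\sum_{\Lambda/\Gamma}\big(|T_k|^2+|\nabla T_k+ikT_k|^2\big)\,dk .
\]
By nondegeneracy and the equivalence of norms in finite dimension, the inner sum is at least $c\sum_g|\widehat F(k+g)|^2$, uniformly in $k$. This proves (ii) for $\beta^2\Omega$. Since $|\Omega|\ge3$,
\[
\kappa(\Omega)=\kappa(\beta^2\Omega)\le\frac{N}{M^2\beta^4|\Omega|}\le\frac{1+9\eps}{3\beta^4}.
\]
Letting $\eps\to0$ and $\beta\to1$ gives $\kappa(\Omega)\le1/3$.
\end{proof}

\section{Sharpness}

\begin{proof}[Proof of Theorem~\ref{sharp}]
This is the classical count of parameters. Fix positive integers $n$ and $m$, and let $N$ be the largest integer below $\dim\P_n/(d+1)$. The functionals $\sum_{i=1}^Nc_i\delta_{x_i}$ with $x_i\in D$ and $0\le c_i\le m$ form a compact subset of $\P_n^*$. This subset has measure zero, because it is a smooth image of a subset of $\R^{(d+1)N}$.

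The map taking $w\in C^\infty(D)$ to the functional $p\mapsto\int_Dpw$ is linear, continuous and onto $\P_n^*$. It is therefore open, and the preimage of the above subset is closed and nowhere dense. The union of these preimages over $n$ and $m$ is the exceptional set. The last assertion of the theorem follows from Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{periodic}]
We show that $\kappa(\Omega)\ge1/(d+1)$ in every dimension. Let $\sigma$ be a stable rule with $N$ nodes per period. The mean number of points in $(k+\Gamma^*)\cap\Omega$, taken over $k\in\R^d/\Gamma^*$, is $|\Omega|N/((2\pi)^d\rho(\sigma))$.

Suppose that this mean exceeds $(d+1)N$. Then there are a set $A\subset\Gamma^*$ with more than $(d+1)N$ elements and a set $X$ of positive measure such that $X+A\subset\Omega$. Some nonzero trigonometric polynomial $T$ with frequencies in $A$ vanishes doubly at all the nodes. The function $F(y)=T(y)\int_Xe^{ik\cdot y}dk$ then violates (ii). Hence $(2\pi)^d\rho(\sigma)/|\Omega|\ge1/(d+1)$.
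\end{proof}

The exceptional set in Theorem~\ref{sharp} cannot be ignored. For admissible weights with special structure, such as those in~\cite{MP}, the minimal number of nodes is $n^2/8+O(n)$. For the uniform weight on a given planar convex body, Theorem~\ref{main} and the classical lower bound place all limit points of $N_n/n^2$ in $[1/8,1/6]$. We do not determine the exact value in that case.

\end{document}
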